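\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\def\Fr{\mathrm{Fr}}
\def\Gal{\mathrm{Gal}}
\def\PGL{\mathrm{PGL}}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cO{\mathcal O}
\def\cT{\mathcal T}
\def\cV{\mathcal V}
\def\EE{\mathbb E}
\def\Fp{\mathbf F_p}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Optimal wild recursive towers are Drinfeld modular}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every asymptotically optimal recursive tower with unbounded wild ramification, over any finite field of square order, comes from isogenies of Drinfeld modules of rank $2$. This proves the wild case of Elkies's modularity conjecture, with modularity understood up to a finite cover.
\end{abstract}

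\maketitle

\section{Introduction}

Let $k$ be the field of $q=p^f$ elements and $k_1$ its quadratic extension. By the Drinfeld--Vl\u adu\c t bound \cite{DV}, curves $C/k_1$ of growing genus satisfy $\limsup\#C(k_1)/g(C)\le q-1$. A sequence for which the ratio tends to $q-1$ is \emph{asymptotically optimal}. The most explicit examples are \emph{recursive towers}. These start from a smooth projective curve $C_1$ and a curve $C_2\subset C_1\times C_1$ whose two projections are finite and separable. Then $C_n$ is the normalization of the curve of chains $(P_1,\dots,P_n)$ with each $(P_j,P_{j+1})\in C_2$. As usual, the $C_n$ are required to be geometrically irreducible and of unbounded genus.

Elkies \cite{E2} showed that the optimal towers of Garcia and Stichtenoth \cite{GS1,GS2} parametrize chains of isogenies between the Drinfeld modules $\phi_T=1+x\tau-\tau^2$. He had already suggested in \cite{E1} that every optimal recursive tower is modular. Later papers derive equations for other Drinfeld modular towers \cite{BB,BBN}, or find a modular interpretation for given equations, also in higher rank \cite{BBGS,CCH}. The general question is recorded as open in \cite{Be,AMW}.

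Here we assume nothing about the equations. Call a tower \emph{wild} if the ramification indices of the maps $C_n\to C_1$ are divisible by arbitrarily high powers of $p$. The towers of \cite{E2} are wild, and the elliptic and Shimura towers of \cite{E1} are not.

\begin{theorem}
Let $\{C_n\}$ be a wild, asymptotically optimal recursive tower over $k_1$. Then there are
\begin{itemize}
\item a global function field $F$, the ring $A$ of its elements regular outside one place $\infty$, and a prime $\mathfrak p$ of $A$ with $\#(A/\mathfrak p)=q$,
\item a finite separable cover $X\to C_1$ over $\bar k$, and a Drinfeld $A$-module $\phi$ over $\bar k(X)$ of rank $2$ and characteristic $\mathfrak p$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(i)] If the images in $C_1$ of two geometric generic points $x,x'$ of $X$ are equal, or form a point of $C_2$, then $\phi^x$ is isogenous to $\phi^{x'}\circ\sigma$ for some $\sigma$ in the finite group $\mathrm{Aut}(A)$.
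\item[(ii)] $\phi$ fails to have potentially good reduction exactly above the points of $C_1$ with unbounded ramification in the tower. In particular $\phi$ is not isotrivial.
\item[(iii)] $\phi$ has supersingular reduction exactly above the points of $C_1$ that lie under a positive limiting proportion of $C_n(k_1)$.
\end{enumerate}
\end{theorem}

An isogeny here is a nonzero additive polynomial intertwining the two modules. Thus $X$ covers a Drinfeld modular curve, and $C_2$ is carried to a Hecke correspondence, possibly twisted by an automorphism of $A$. This is modularity up to a finite cover, as in Mochizuki's theorem on complex correspondences \cite{Mo} and Krishnamoorthy's question in characteristic $p$ \cite{K1}. We do not prove that $X$ is a congruence cover, and we make no claim about towers that are not wild.

Section 2 attaches a group and a differential to the tower. The group and Lemma 1 follow \cite{K1} (see also \cite{HP}), and the differential is modelled on Ihara's \cite{Ih}. Section 3 contains local estimates. Section 4 proves a fixed point theorem, using the periodicity argument of Lange and Stuhler \cite{LS}. In Section 5 we use it to build a local shtuka, which plays the part of the versal $p$-divisible groups in \cite{K2}. The last section turns this into a Drinfeld module.

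\section{Cusps and split points}

If the projections of $C_2$ have degrees $d,d'$, then $\#C_n(k_1)=O(\min(d,d')^n)$ and $g(C_n)\gg\max(d,d')^n$. So $d=d'$. Put $K=k_1(C_1)$, with separable and algebraic closures $K^s\subset\bar K$. Call $b'$ a successor of $b$, and $b$ a predecessor of $b'$, if $(b,b')\in C_2$. Let $O\subset C_1(K^s)$ be the smallest set that contains the generic point $a$ and is closed under both relations. The fields $k_1(b)$, $b\in O$, generate an infinite Galois extension $M/K$.

Let $G$ be the group of $k_1$-automorphisms of $K^s$ that preserve $O$. It is transitive on $O$, and is generated by its compact open subgroup $\Gal(K^s/K)$ and one more element. The letter $G'$ denotes an open subgroup of finite index. Such a group is generated by any of its open subgroups and finitely many further elements, which we call its generators. An object is \emph{$G$-finite} if some $G'$ fixes it. A $G$-finite function is constant: otherwise a symmetric function of its conjugates would be a nonconstant function on $C_1$ that is constant on the infinite set $O$.

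\subsection*{Ramification}
Fix a place $P$ of $K^s$, with valuation $v$. For $K\subset L\subset K^s$, let $\delta(L)$ be the supremum of the valuations of the differents of the finite subextensions of $L/K$. Differents add in towers and do not increase under base change. So if $\delta(L)<\infty$, there is a largest field $\tilde L\supset L$ with $\delta(\tilde L)=\delta(L)$. It does not change if we enlarge $L$ inside $\tilde L$, or replace the base $K$ by another $k_1(b)\subset L$.

Starting at $a$, choose independently a uniformly random infinite chain of successors and one of predecessors. Let them generate $L^+$ and $L^-$. Take one place above each $x\in C_1(\bar k)$, with $v(K^*)=\mathbf Z$. The Hurwitz formula for the first, last and middle projections gives
\[
\lim\frac{2g(C_n)-2}{d^{n-1}}=2g(C_1)-2+\sum_x\mathbf E\,\delta(L)
\qquad(L=L^+,\ L^-,\ L^+L^-).
\]
The limit is finite by optimality. Hence the three fields almost surely have the same $\tilde L$. Since $L^+$ and $L^-$ are independent, this is almost surely one fixed field $\Lambda_P$. Considering the two-sided chains through a given edge, we see that $\Lambda_P$ is unchanged when $a$ is replaced by a neighbour. So it contains every $k_1(b)$. That is, $\Lambda_P=\tilde M$ and $\mathbf E\,\delta(L)=\delta(M)$.

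Regard $C_2(\bar k)$ as the set of edges of a graph on $C_1(\bar k)$. The function $x\mapsto\delta(M)$ is constant along edges unramified for both projections, and vanishes on components having only such edges. So it takes finitely many values. Being summable, it has finite support. We call $P$ a \emph{cusp} if $M$ is not discretely valued at $P$. This happens exactly above the points with unbounded ramification in the tower.

\subsection*{Rational points}
Hats denote completions. The limit of $\#C_n(k_1)/d^{n-1}$ is the sum over $x\in C_1(k_1)$ of the expectation of $1/[\hat L^+:\hat K]$, taken on the event that $\hat L^+/\hat K$ is finite and totally ramified. We claim that on this event $\hat L^+=\hat M$ almost surely.

By Krasner's finiteness theorem there are only countably many candidates $R$ for $\hat L^+$. Fix one of positive probability. Then $\Lambda_P$ is unramified over $R$. So the extensions $R/\widehat{k_1(b)}$, for $b\in O\cap C_1(R)$, have bounded degree and different. These points $b$ therefore lie in finitely many orbits of $\mathrm{Aut}(R/k_1)$, with finite stabilizers. As for any finite Markov chain, almost every chain that stays in these orbits enters a union $Z$ of them containing all $d$ successors of each of its points. Count the points and edges of $Z$ modulo $\mathrm{Aut}(R/k_1)$, each with weight $1/\#(\text{stabilizer})$. The average number of predecessors in $Z$ is then $d$, so $Z$ is closed under predecessors too. Thus $O\subset C_1(R)$, as claimed.

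Let $S$ be the set of places at which $\hat M$ is a local field with residue field $k_1$. The limit above is then $\sum1/e_x$, taken over the points $x$ under $S$, where $e_x$ is the ramification index in $M$.

Let $N$ be the largest extension of $M$ that is unramified off the cusps, split at $S$, and contained in $\Lambda_P$ for every cusp $P$. It is stable under $G$. A \emph{level} is a curve $X$ with $K\subset k_1(X)\subset N$ such that $N/k_1(X)$ is unramified off the cusps. All large enough finite subextensions give levels. Write $X^\circ$ for the complement of the cusps, $S_X$ for the set of points under $S$, and $D_X$ for the different of $N/k_1(X)$. This is a real divisor on $X$, supported on the cusps. Its coefficients are at least $1$, and by wildness one of them exceeds $1$. Optimality now reads
\begin{equation}\label{opt}
(q-1)\bigl(2g(X)-2+\deg D_X\bigr)=2\,\#S_X .
\end{equation}
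Since $S_X$ splits in $N$, the Drinfeld--Vl\u adu\c t bound gives:
\begin{equation}\label{full}
\text{every infinite Galois subextension of $N/k_1(X)$ has different $D_X$.}
\end{equation}

\subsection*{The differential}
We identify real divisors on finite covers of $C_1$ with their pull-backs. Write $S$ also for the divisor $S_X$, and normalize degrees by $\deg S=1$.

\begin{lemma}
Every $G$-finite divisor is a multiple of $S$.
\end{lemma}

\begin{proof}
Invariance is a rational linear condition, so it suffices to show that a $G$-finite rational divisor of degree $0$ vanishes. Class groups are finite, so a multiple of it is the divisor of a function $h$. The generators of some $G'$ multiply $h$ by roots of unity. So a power of $h$ is $G$-finite, hence constant.
\end{proof}

In particular, a $G$-finite divisor supported on the cusps is zero. Applying this to $P\mapsto\delta(N')-\delta(N)$, we find:
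\begin{equation}\label{auto}
\text{a finite extension $N'/N$ stable under some $G'$ lies in $\Lambda_P$ for all cusps $P$.}
\end{equation}
Also $D_X$ is rational. Indeed, for a differential $\xi$ the divisor $(\xi)+D_X$ is independent of the level, and $G$ changes it by principal divisors. So any $\mathbf Q$-linear map $\mathbf R/\mathbf Q\to\mathbf R$, applied to the coefficients of $D_X$, gives an invariant divisor on the cusps.

By (\ref{opt}) there is now a differential $\omega_0$ of some weight $r>0$ with divisor $r(\frac2{q-1}S-D_X)$ on every large level. It is $G$-finite. Suppose that $p\mid r$, and write $\omega_0=h\,dy^r$. Then $dh/h$ is independent of $y$ and $G$-finite, so its $r$-th power is a constant multiple of $\omega_0$. But $dh/h$ has only simple poles, so $dh=0$ and $\omega_0$ is a $p$-th power. We may thus take $p\nmid r$.

Let $\omega$ be an $r$-th root of $\omega_0$ over $K^s$. The $G$-finite differentials of weight $m\in\mathbf Z$ form the line $\bar k\omega^m$. The Cartier operator $\mathsf C$ preserves $G$-finiteness and lowers pole orders greater than $1$. Hence $\mathsf C\omega=0$, so \emph{$\omega$ is exact}.

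Put $\eta=\omega^{q-1}$. At $s\in S$, with $x$ a uniformizer on a level, we have $\eta=(c_s+\cdots)x^2dx^{q-1}$. Changing $x$ multiplies $c_s$ by a norm from $k_1$ to $k$. The level sets of $c_s^{q-1}$ are therefore $G$-finite divisors, and by Lemma 1 there is only one. Scale $\omega$ so that all $c_s\in k^*$. By Hensel's lemma the field of definition of $\eta$ is then split at $S$, and it is unramified off the cusps. By (\ref{auto}), $\eta$ is defined over $N$.

\section{Ramification at a cusp}

Fix a cusp $P$ and put $\Lambda=\Lambda_P$. Write $\partial h=dh/\omega$ and $\wp e=e-e^q$. For sequences, $h_i\approx h_i'$ means $\liminf v(h_i-h'_i)\ge0$.

Let $K'\subset\Lambda$ be a finite extension of the strict henselization of a level, such that $\omega$ is defined over $K'$. Let $u$ be a uniformizer, with $v(u)=1$. Let $I=\Gal(\Lambda/K')$, and let $b$ be the supremum of its upper ramification breaks. The pole order of $\omega$ is the different of $\Lambda/K'$, so
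\begin{equation}\label{E}
\omega=(\text{unit})\,u^{-E}\frac{du}u,\qquad E=\int_0^b\Bigl(1-\frac1{\#I^w}\Bigr)dw .
\end{equation}
As $\omega$ is exact, $E>0$. This holds for every $K'$, so the wild inertia is infinite, and $v(\partial h)>v(h)$ for $h\in\Lambda^*$. From (\ref{E}) we get $E\le b<2E$.

Let $H_n$ be $u^n$ times the $n$-th Hasse derivative, so that $H_nu^j=\binom jnu^j$. Then
\begin{equation}\label{cauchy}
v(H_nh)\ge v(h)-nb\qquad(h\in\Lambda).
\end{equation}
Indeed, let $h$ lie in a finite Galois subextension with uniformizer $\pi$, and write $u$ as a series $u(\pi)$. The zeros of $u(\pi+\epsilon)-u(\pi)$ are the $\gamma\pi-\pi$. So this series maps the disc $v(\epsilon)>\max_{\gamma\ne1}v(\gamma\pi-\pi)$ isomorphically onto a disc, which by Herbrand's formula contains the disc $v>1+b$. There the Taylor series of $h$ in $u$ converges and has constant valuation, which gives (\ref{cauchy}).

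We record three facts about sequences in $\Lambda$. The letter $Q$ denotes a power of $p$.

\smallskip
(A) \emph{If $\partial h_i\approx0$, then $h_i\approx y_i^p$ for some $y_i\in\Lambda$.} Choose $K'\ni h_i$ so large that $u^E$ has small valuation in a fixed normalization, and remove the polar terms with exponent divisible by $p$.

\smallskip
(B) \emph{If $\wp e_i\approx\wp e\in\Lambda$, then $e_i\approx e$ and $e\in\Lambda$.} The first claim is clear. So $a_i(e-e_i)$ is integral for some $a_i\in\Lambda$ with $0<v(a_i)\to0$. It satisfies a monic integral equation with derivative $-a_i^{q-1}$. Hence $\delta(\Lambda(e))=\delta(\Lambda)$.

\smallskip
(C) \emph{Let $\kappa\in K'$ and $\kappa+y_i^Q\approx0$. If $\kappa$ contains a term $u^{-j}$ with $p^r\,\|\,j$ and $p^r<Q$, then $j\le p^rb$.} Apply (\ref{cauchy}) with $n=p^r$.

\begin{lemma}
Let $\kappa,y_i\in\Lambda$ satisfy $\kappa+y_i^Q\approx0$, and let $c\in\bar k$.
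\begin{enumerate}
\item[(a)] If $\partial y_i\approx z\in\Lambda$ and $\mathsf C(z\omega)=c\,\omega$, then $c=0$.
\item[(b)] If $p=2$, $(\partial y_i)^q\approx z\in\Lambda$ and $\partial z=c$, then $c=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $K'$ containing $\kappa$ and $z$, and suppose that $c\ne0$.

(a) Write $z\omega=\beta\,du/u$. Since $H_Q(y^Q)=(H_1y)^Q$, (\ref{cauchy}) gives $v(H_Q\kappa+\beta^Q)\ge-Qb$. Now $\beta$ contains a term $u^{-pE}$, while $H_Q\kappa$ has no term with exponent divisible by $pQ$. So $pE\le b$, contradicting $b<2E$.

(b) Suppose first that $b=E$. By (C) we can write $\kappa=\kappa_0-y^Q$ with $v(\kappa_0)\ge-QE$. Applying (\ref{cauchy}) with $n=Q$ to $\kappa_0+(y_i-y)^Q$ gives $\partial y_i\approx\partial y$. So $z-(\partial y)^q$ is integral, and $v(\partial z)>0$, a contradiction.

Now let $b>E$. Then $I^w$ is finite and nontrivial on some interval $0<w_0\le w\le w_1$. Take an involution $\gamma\in I^{w_1}$. Let $\pi$ run over uniformizers of larger and larger finite Galois subextensions. Then $v(\pi)$ and $v(\omega/d\pi)$ tend to $0$, and $v(\gamma\pi-\pi)$ decreases to a limit $s\ge(w_1-w_0)/\#I^{w_0}>0$.

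Put $z_i=(\partial y_i)^q-z$. We have $z_i\approx0$ and $\partial z_i=c$, so Taylor's formula in $\pi$ gives $v(\gamma z_i-z_i)\to s$. On the other hand, $\gamma z_i-z_i=(\partial\epsilon_i)^q$ with $\epsilon_i=\gamma y_i+y_i\approx0$. The element $\epsilon_i$ is fixed by $\gamma$, and the different over the fixed field of $\gamma$ is $\gamma\pi-\pi$. So $\liminf v(\partial\epsilon_i)\ge s$. This gives $s\ge qs$, a contradiction.
\end{proof}

\section{A fixed point theorem}

Let $T$ be the tangent bundle, and $\cT^m$ the union over all levels of $H^0(X^\circ,T^m)$. The curves $X^\circ$ are affine, so the $p$-th power map, the canonical connection and the Cartier operator form an exact sequence
\[
0\to\cT^m\to\cT^{pm}\xrightarrow{\nabla}\cT^{pm-1}\xrightarrow{\mathsf C}\cT^{m-1}.
\]
In computations at a cusp or over $K^s$ we trivialize $T$ by $\omega$. Then $\nabla$ becomes $\partial$.

\begin{prop}
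Let $m=p^l-1$ with $1\le l\le f$. Let $c_g\in\cT^m$ be a cocycle on $G'$ that vanishes on $\Gal(K^s/k_1(X))\subset G'$ for some level $X$. Let $G'$ act on $T^m\otimes\bar K$ by $g*z=gz+c_g$. Suppose given, for each cusp $P$, a sequence $z_{P,i}\in\Lambda_P$, with $g*z_{P,i}\approx z_{gP,j}$ as $i,j\to\infty$.

Then there is a fixed point $z$ with $z\approx z_{P,i}$ for all $P$. Either $z\in\cT^m$, or else $p=2$, $m=1$, $z^q$ is defined over $N$, and $\nabla z^q\in\bar k^*\eta^{-1}$.
\end{prop}

\begin{proof}
For $z\in T^m\otimes\bar K$ define an effective divisor $\Delta(z)$. Off the cusps it is the polar divisor of $z$, and at a cusp it has coefficient $\lim_i\max(0,-v(z-z_{P,i}))$. Then $\Delta(g*z)=g\Delta(z)$. The product formula for $(z-z')\omega^m$ gives
\[
\deg\Delta(z)+\deg\Delta(z')\ge2m/(q-1)\qquad(z\ne z').
\]
So at most one $z$ has $\deg\Delta(z)<m/(q-1)$. Suppose that none does.

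Fix $n$ and a cusp $P$. For large $i$, the local conjugates of $z_{P,i}^{p^n}$ over $k_1(X)$ differ by elements of valuation at least $-1$. The different of $\Lambda_P$ is finite, so each finite local subextension contains an element $\theta$ of trace $1$ with $v(\theta)\ge-O(1)$. Then $z_P^{(n)}=\mathrm{Tr}(\theta z_{P,i}^{p^n})$ lies in the local field of $X$, and $v(z_P^{(n)}-z_{P,i}^{p^n})\ge-O(1)$, uniformly in $n$.

Let $\cE_n$ be the bundle on $X$ that equals $T^{mp^n}\oplus\cO$ on $X^\circ$, and whose sections at a cusp are the pairs $(y,y')$ with $y'$ and $y-y'z_P^{(n)}$ integral. Its degree is $-2mp^n/(q-1)+O(1)$. The line spanned by $(z^{p^n},1)$ has degree $-p^n\deg\Delta(z)+O(1)$. By our supposition, all line subbundles have degree at most $\frac12\deg\cE_n+O(1)$. As $k_1$ is finite, the $\cE_n$ fall into finitely many classes up to twist.

For each generator $g$ of $G'$, the matrix $\mat1{c_g^{p^n}}01$ identifies the two pull-backs of $\cE_n$ to the curve with function field $k_1(X)\cdot gk_1(X)$, up to uniformly bounded poles at the cusps. The two pull-backs have equal degree, so projectively there are finitely many possibilities for these maps too. Hence for some $n<n'$ there is an equivariant isomorphism $\Phi:\mathbf P\cE_{n'}\to\mathbf P\cE_n$.

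The fixed points of $\Phi\circ\Fr^{n'-n}$, where $\Fr$ is the $p$-th power map, form a $G'$-stable \'etale cover of $X^\circ$ of degree at least $3$. Two of them are integral at a given place in $S$. Their difference is nonzero and $G$-finite, so it is a multiple of $\omega^{-mp^n}$. But this has a pole on $S$, a contradiction.

Thus exactly one $z$ has $\deg\Delta(z)<m/(q-1)$. It is fixed, and by Lemma 1 $\Delta(z)$ is a multiple of $S$. Let $n$ be minimal such that $z^{p^n}$ is defined over $k_1(X)$, and let $r$ be the pole order of $z^{p^n}$ on $S$. Then $r(q-1)\le mp^n-1$. If $n=0$, then $r=0$ and $z\in\cT^m$. Otherwise $\nabla z^{p^n}$ is nonzero and invariant, so it has a pole of order $2(mp^n-1)/(q-1)$ on $S$. Hence $r\ge1$ and
\[
2(mp^n-1)\le(r+1)(q-1)\le2r(q-1)\le2(mp^n-1).
\]
So $r=1$ and $mp^n=q$. This forces $m=1$ and $p=2$.
\end{proof}

\section{Local shtukas}

Let $\varphi$ raise the coefficients of a series in $t$ to the $q$-th power, and put $\mu=\mat100t$. By a \emph{shtuka} on $X^\circ$ we mean a projective local shtuka of rank $2$ and dimension $1$ (cf.\ \cite{Ha}). It is given locally by $\tau=\mu U$ with $U\in\PGL_2(\cO[[t]])$, and glued by changes of basis
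\[
U\mapsto(V^\mu)^{-1}U\varphi(V),\qquad
V=\mat ab{tc}d,\quad V^\mu=\mu^{-1}V\mu=\mat a{tb}cd ,
\]
with $V$ taken modulo scalars. A shtuka \emph{of length $n$} is defined in the same way, with $U,a,b,c,d$ taken modulo $t^n$. For example, the module $\phi_T=1+x\tau-\tau^2$ of \cite{E2} gives $U=\mat x110$, with $t=1-T$.

Put $\Psi=dU\,U^{-1}\bmod t$. A change of basis multiplies $\Psi_{12}$ by $d/a$, and preserves $U_{11}^2\Psi_{12}^{q-1}/\det U\bmod t$. We consider only shtukas for which $\Psi_{12}$ has no zeros and this last form equals $\eta$. Then $U_{11}\bmod t$ vanishes exactly on $S$. A shtuka is \emph{split} if its fibre at each point of $S$ is isomorphic over $k_1$ to $U_0=\mat0110$. Note that $(\mu U_0)^2$ is scalar.

\subsection*{Length one}
Let $w$ be a section of $T^q(S)$ on $X^\circ$ with $\nabla w=\eta^{-1}$, taken modulo $q$-th powers of vector fields. Such sections exist because $\omega$ is exact. For a local generator $\vartheta$ of $T^{-1}$, the function $w\vartheta^q$ is an \'etale map to $\mathbf P^1$. So we can choose $U$ with $U_{12}/U_{11}=w\vartheta^q$ and $\Psi_{12}=\vartheta$. Different choices differ by a change of basis, and we get a shtuka of length $1$ with form $\eta$. Its fibre at $s\in S$ can be written $\mat01\lambda0$, with $c_s=-\lambda^{-q}$ for a suitable uniformizer. So $\lambda\in k^*$ is a norm from $k_1$, and the shtuka is split.

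\subsection*{Lifting}
The lifts of a shtuka from length $n\ge1$ to length $n+1$ are locally $(1+t^nB)U$, with $B$ a matrix modulo scalars. A change of basis that is trivial modulo $t^n$ adds to $B$ a matrix
\begin{equation}\label{gauge}
-\mat00ce+U\mat0{b^q}0{e^q}U^{-1}.
\end{equation}
The second term is killed by the connection $B\mapsto dB-[\Psi,B]$. The first adds $e\Psi_{12}$ to $(dB-[\Psi,B])_{12}$. So a unique $e$ makes this entry zero, and then $B_{12}$ determines $B_{22}-B_{11}$. Further, $c$ removes $B_{21}$, and $b$ adds $b^qU_{11}^2/\det U$ to $B_{12}$. Hence lifts are classified by the vector field $B_{12}/\Psi_{12}$ modulo $\eta$ times $q$-th powers of vector fields. This description does not depend on the basis.

The same computation shows that our shtukas have no automorphisms. (In length $1$, the invariance of $\Psi_{12}$ gives $a=d$, and then $b=c=0$.) So they glue and descend as soon as their isomorphism classes do.

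The automorphisms of $U_0$ over $k_1$ are represented by the $V$ with $d=\varphi(a)$ and $c=\varphi(b)$, and these lift to all lengths. If $U=U_0$ at $s$, then (\ref{gauge}) shows that the lift is split at $s$ exactly when $B_{12}=0$ and $B_{22}-B_{11}\in k$ there. That is, the vector field must be $(\beta x+\cdots)\,d/dx$ with $\beta\in k$. Dividing by $\eta$, we find that \emph{the split lifts form a torsor under the sheaf of sections $y$ of $T^q(S)$, modulo $q$-th powers, with $\partial y\in k$ on $S$}. (Here $\partial y=\eta\nabla y$ takes the value $-\beta$ at $s$.)

Let $w$ define the underlying shtuka of length $1$, and put
\[
\Pi y=y-w\,(\partial y)^q,\qquad\text{so that}\quad\partial\,\Pi y=\wp(\partial y).
\]
The operator $\Pi$ maps our sheaf to the sheaf $T^q/T$ of sections of $T^q$ modulo $q$-th powers, with kernel $kw$. To solve $\Pi y=y'$, take $y=y'+we^q$ with $\wp e=\partial y'$. This requires an \'etale cover that is split at $S$.

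Write $[\kappa]$ for the shtuka $U=\mat1\kappa01$ over $K^s$, where $d\kappa\in k^*\omega$. Isomorphisms between such shtukas are triangular. They add $\varphi(b)-tb$ to $\kappa$ and multiply it by units of $k[[t]]$. Thus $t$ acts on $\kappa$ as $\Fr^f$, and we may take $\kappa\in K^s$. In length $n$ it is determined modulo $q^n$-th powers and up to $k[[\Fr^f]]^*$. By (\ref{gauge}),
\begin{equation}\label{diff}
[\kappa+h^{q^n}]-[\kappa]=\Pi h .
\end{equation}
Call a shtuka of finite length \emph{moderate} if for each cusp $P$ it is isomorphic to $[\kappa_i]$, for a sequence $\kappa_i\approx0$ in $\Lambda_P$ with $d\kappa_i=\omega$.

\begin{prop}
There is a compatible sequence of split, moderate, $G$-finite shtukas $\cH_n$ of length $n$, each defined on some level.
\end{prop}

\begin{proof}
We construct $\cH_{n+1}$. If $n=0$, let $Z$ be the set of all $w$ as above. At each cusp (A) provides primitives $\kappa_i\approx0$ of $\omega$. If $n\ge1$, push the torsor of split lifts of $\cH_n$ forward by $\Pi$, and let $Z$ be the set of global sections of the result. It is nonempty because $X^\circ$ is affine. Take the $\kappa_i$ given by moderateness. After applying polynomials in $\Fr^f$ of degree less than $n$, we may assume that they are congruent modulo $q^n$-th powers.

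In both cases write $\kappa_i=\kappa+h_i^{q^n}$ with $\kappa=\kappa_1$. Let $\zeta_{P,i}$ and $\zeta_P$ be the $\Lambda_P$-points of $Z$ given by $[\kappa_i]$ and $[\kappa]$. Their difference is $h_i$ if $n=0$, and $\Pi^2h_i$ otherwise. The stabilizer $G'$ of $\eta$ and $\cH_n$ acts on $Z$. Since $w\equiv\kappa_i$ modulo $q$-th powers, $\Pi$ preserves the relation $\approx0$ modulo $q$-th powers. So (\ref{diff}) gives $g\zeta_{P,i}\approx\zeta_{gP,i'}$ modulo $q$-th powers, as $i,i'\to\infty$.

We claim that for $0\le j\le f$ there is $\zeta\in Z$ with
\[
g\zeta-\zeta=c_g^{p^j}\quad(c_g\in\cT^{q/p^j}),\qquad
\zeta_{P,i}-\zeta\approx y_{P,i}^{p^j}\quad(y_{P,i}\in\Lambda_P).
\]
This is trivial for $j=0$, and also for $j=1$ if $n=0$. Suppose that it holds for some $j<f$. Apply Proposition 3 to $\nabla c_g$ and $\partial y_{P,i}$, obtaining a fixed point $z$. We show that the exceptional case does not occur and that $\mathsf Cz=0$. Outside the exceptional case $\mathsf Cz$ is invariant, so it is constant in the trivialization by $\omega$. Fix a cusp and put $y_0=\zeta_P-\zeta$.

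Let $j=0$, so that $n\ge1$. Then $\wp^2(\partial h_i)\approx z-\partial y_0$. By (B), $\partial h_i\approx z'$ for some $z'\in\Lambda$; in the exceptional case this holds instead for $(\partial h_i)^q$. The operator $\wp$ changes neither $\partial z'$ nor $\mathsf C(z'\omega)$. So Lemma 2, applied to $\kappa+h_i^{q^n}$, gives both assertions. It also gives $z'=\partial h$ with $h\in\Lambda$. Replace $\kappa$ by $\kappa+h^{q^n}$. From now on $\partial h_i\approx0$, and hence $\zeta_{P,i}-\zeta_P\approx h_i$ modulo $q$-th powers, as for $n=0$.

Let $j\ge1$. Then $y_{P,i}^{p^j}\approx h_i+y_0$, after changing $y_{P,i}$ by $p$-th powers. Thus
\[
(\kappa-y_0^{q^n})+y_{P,i}^{p^jq^n}\approx0,
\]
and again Lemma 2 gives both assertions.

Therefore $z=\nabla y$ with $y\in\cT^{q/p^j}$. By (A), $\zeta+y^{p^j}$ satisfies the claim for $j+1$.

At $j=f$ we have an invariant $\zeta$ with $h_i\approx\zeta-\zeta_P$ modulo $q$-th powers. If $n=0$, it defines $\cH_1$. If $n\ge1$, there are $q$ split lifts above $\zeta$. They are $G$-finite, and are defined over $N$ by (\ref{auto}). At a cusp they are $[\kappa+h^{q^n}]$ with $\Pi^2h=\zeta-\zeta_P$. Here $\partial h$ is integral and lies in $\Lambda$. So $h\approx h_i$ modulo $q$-th powers, and the lifts are moderate.
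\end{proof}

\begin{prop}
The limit $\cH$ of the $\cH_n$ is defined on one level $X$ and is $G$-finite. At each cusp it has the form $\tau=\mat1{\sum\kappa_nt^n}0t$ over a tame extension $K'$, where the $\kappa_n$ have bounded poles and no polar terms with exponent divisible by $q$.
\end{prop}

\begin{proof}
A $G$-finite section of $T^q/T$ is zero. Otherwise it is $c^{p^j}$ with $j<f$ and $\nabla c\ne0$, and $\nabla c$ would have a pole on $S$. So $\cH_1$ is determined by $\eta$, and two $G$-finite split lifts differ by $\beta w$ with $\beta\in k$. By (\ref{gauge}), this is the effect of the substitution $t\mapsto t+\beta t^{n+1}$. Substitutions preserve splitness, because units of $k[[t]]$ are norms from $k_1[[t]]$. By induction, each $g\in G$ fixing $\eta$ satisfies $g\cH\cong\sigma_g^*\cH$ for a unique automorphism $\sigma_g:t\mapsto t+\cdots$ of $k[[t]]$. We must show that $\sigma$ has finite image.

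Put $W=\varprojlim K^s/(K^s)^{p^n}$. It is a torsion-free module over the twisted power series ring $\EE=\bar k\{\{\Fr\}\}$. Over $K^s$ we have $\cH\cong[\kappa]$ with $\kappa\in W$. Trivializing the diagonal of $\sigma_g^*[\kappa]$ shows that $g\kappa=\Theta_g\kappa$ with $\Theta_g\in\EE^*$. If $\Theta_g=1$, then $\sigma_g=1$.

Suppose that $\sigma$ has infinite image on the Galois group of a level. Use the notation of Section 3. By moderateness, $I$ acts on $\kappa$. By (\ref{full}) and (\ref{E}), $\#I^w=\#\Theta(I^w)$ for almost all $w$. For $w>0$ the group $\Theta(I^w)$ lies in the torsion-free group $1+\Fr\,\EE$, so it is trivial or infinite. Hence $b=E$. By (\ref{cauchy}) and moderateness, the elements $a_r=u^{p^rE}H_{p^r}\kappa$ are then integral, and $a_0$ is a unit. Take $\gamma\in I$ with $\Theta_\gamma=1+c\,\Fr^r+\cdots$ and $c\ne0$. Then $\gamma a_r-a_r=c\,a_0^{p^r}$ is a unit, which is impossible for an element of inertia. So $\cH$ is defined on a level $X$.

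At a cusp of $X$, let $K'$ be the tame extension over which $\omega$ is defined. Now $\Theta$ maps $I$ into $1+\Fr^fk[[\Fr^f]]$, a product of copies of $\mathbf Z_p$. A totally ramified $\mathbf Z_p$-extension has unbounded breaks, so $I$ fixes $\kappa$. Thus $\kappa=\sum\kappa_n^{q^n}$ with $\kappa_n\in K'$ free of polar terms with exponent divisible by $q$. By (C), $v(\kappa_n)\ge-qb$.

In particular, the diagonal part of $\cH$ at each cusp of $X$ becomes constant over a finite extension. The ratio of its Frobenius eigenvalues is a nonzero element of $tk[[t]]$. Raise these ratios to powers that make their valuations equal. Their multiples by $k^*$ form a finite set, which every $\sigma_g$ permutes. Since $k((t))$ is finite over $k((\alpha))$ for each $\alpha$ in this set, $\sigma$ has finite image.
\end{proof}

\section{Drinfeld modules and isogenies}

\subsection*{Algebraization}
Consider an isomorphism between two triangular forms with bounded poles. Its corner entry $\sum b_nt^n$ is such that the $b_n^q-b_{n-1}$ have bounded poles, and so the $b_n$ have bounded poles. If both forms are reduced as in Proposition 5, the $b_n$ are integral. The bases of Proposition 5 therefore define Galois-stable lattices at the cusps. These extend the bundle of matrix algebras of $\cH$ to a vector bundle on $X\times\mathrm{Spf}\,k[[t]]$. The multiplication, the maps $t\,\mathrm{Ad}(\tau)^{\pm1}$, and the isomorphisms given by the generators of the stabilizer of $\cH$ all have bounded poles.

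By Grothendieck's existence theorem all these data are algebraic. Together with the identifications of the fibres on $S$, they are defined over a finitely generated $k[t]$-subalgebra of $k[[t]]$. By Artin approximation \cite{Ar} we may specialize this subalgebra to algebraic power series, without changing anything modulo $t$. The coefficients then lie in a global field $F\subset k((t))$, with a place $\mathfrak p$ at $t=0$. Finally we place the $f$ Frobenius twists on the $f$ components of $X^\circ\otimes_{\Fp}F$, which replaces $\varphi$ by $\Fr$.

The result is an Azumaya algebra $\cA$ of rank $4$ on $X^\circ\otimes_{\Fp}F$, with an isomorphism $\tau:\Fr^*\cA\to\cA$. For a closed point $x\in X^\circ$, of degree $\deg x$ over $\Fp$, the power $\tau^{\deg x}$ acts on the fibre as an element of $\PGL_2$. Let $j_x\in F$ be its invariant $\mathrm{tr}^2/\det$. We have:
\begin{itemize}
\item the isomorphism class of $(\cA,\tau)$ over $N$ is $G$-finite;
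\item $\tau^{\deg x}$ is trivial for $x\in S_X$;
\item $j_x$ is nonconstant for $x\notin S_X$.
\end{itemize}
Indeed $t\,\mathrm{Ad}(\tau)$ is integral at $\mathfrak p$, and off $S$ its reduction is not nilpotent, so $j_x$ has a pole of order $(\deg x)/f$ at $\mathfrak p$. Call any $(\cA,\tau)$ with these three properties an \emph{$F$-structure}.

Let $v$ be a place of $F$, with uniformizer $t_v$ and residue degree $f_v$ over $\Fp$. Then $\tau^{f_v}$ defines a projective isocrystal over $K^s((t_v))$. Let $m_v\ge0$ be the difference of its two slopes. It is an integer, and an extension of $F$ multiplies it by the local degree. Call $v$ \emph{active} if $m_v>0$. For our structure $m_{\mathfrak p}=1$. For almost all $v$ everything is $v$-integral. Then $v$ is not active, and the $\tau$-invariants give $\rho_v:\pi_1(X^\circ)\to\PGL_2(\cO_v)$, under which Frobenius at $x$ has invariant $j_x$.

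\begin{lemma}
For almost all $v$, the image of $\rho_v$ is Zariski dense, and its inertia group at every cusp is infinite. Two $F$-structures with the same $j_x$ for almost all $x$ are uniquely isomorphic.
\end{lemma}

\begin{proof}
By (\ref{auto}), the field cut out by $\rho_v$ lies in $N$. If the image were not dense, it would be triangular on some level. The diagonal character would have bounded conductor and a split place, hence finite order by class field theory. Then all $j_x$ would be constant. So the image is dense, and (\ref{full}) gives the claim on inertia.

Given two structures with the same $j_x$, consider the Zariski closure of the image of $\rho_v\times\rho'_v$. It surjects onto both factors, and by Chebotarev's theorem the two functions $\mathrm{tr}^2/\det$ agree on it. So it is the graph of a unique conjugation. We now use the Tate conjecture for Frobenius modules with coefficients in $F$ over a finitely generated field \cite{Tag,Tam}: for modules \'etale at $v$, the space $\mathrm{Hom}\otimes_FF_v$ is the space of Galois homomorphisms between the $v$-adic realizations. It shows that the scheme of algebra isomorphisms is a single reduced point over $\bar F_v$, hence over $F$. The resulting isomorphism has no poles on $X^\circ\otimes F$, since its polar divisor equals its own Frobenius pull-back.
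\end{proof}

By Tsen's theorem, $\cA$ is the endomorphism algebra of a module $\cV$ of rank $2$ over $\bar K\otimes F$. The map $\tau$ lifts to $\cV$ up to a line bundle. By Lang's theorem for the Jacobian of $F$, a twist of $\cV$ removes this line bundle. So we have $\tau:\Fr^*\cV\cong\cV$, defined over a finite extension of $\bar k(X)$.

\begin{lemma}
Let $v$ be active for an $F$-structure, and let $v'$ be a place with $m_{v'}=1$ for an $F'$-structure. Let $x$ range over a small enough dense open subset of a common level. Then $j_x\mapsto j'_x$ is an isomorphism between the fields generated by these elements, and it carries $v$ to $v'$.
\end{lemma}

\begin{proof}
Put $m=m_v$. The slope filtration gives $\tau^{f_v}=\mat1{\kappa_v}0{t_v^m}$ over $K^s((t_v))$, in a basis that is regular above a dense open subset of $X$. After rescaling, $\kappa_v$ has a class in
\[
K^s[[t_v]]\big/(\Fr^{f_v}-t_v^m)\cong W^m .
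\]
The ring $\cO_v$ acts here by matrices over $\EE$, with $t_v^m$ acting as $\Fr^{f_v}$.

We first show that $\kappa_v\ne0$. Otherwise the filtration splits, uniquely and hence over the field of definition of $\cV$. Let $y$ be a local parameter at a point above $S$. The splitting defines a line of lattices $L_i$, $i\in\mathbf Z$, over $\bar k((y))[[t_v]]$, which $\tau^{f_v}$ shifts by $m$ up to homothety. Intersect them with the free module over $\bar k[[y,t_v]][1/t_v]$ whose endomorphism algebra is $\cA$. The intersections are reflexive, hence free, over $\bar k[[y,t_v]]$; call them $L_i$ again. The two neighbours of $L_i$ define two saturated lines in $L_i/t_v$. Let $l_i$ be their intersection multiplicity at $y=0$. Then $l_{i+m}=p^{f_v}l_i$ for all $i\in\mathbf Z$, so all $l_i=0$. Hence the $L_i/y$ again form a line of lattices shifted by $m$. This contradicts the triviality of Frobenius on $S$.

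The elements of some $G'$ multiply $\kappa_v$ by elements of $F_v^*$. These are units, since $G'$ preserves divisibility by $\Fr$. So the components of $\kappa_v$ are $G$-finite modulo every power of $\Fr$. Any $\kappa'\in W$ with this property lies in $\EE\kappa$, where $\cH\cong[\kappa]$. Indeed $d\kappa'=c\,\omega$, so $\kappa'-c\kappa=\Fr\,\kappa''$, where $\kappa''$ has the same property, and we iterate. This also applies to $\kappa_{v'}$. After multiplying $\kappa_v$ by a power of $t_v$, we get $\kappa_v=\Xi\kappa_{v'}$ with $0\ne\Xi\in\EE^m$.

Let $\gamma$ be an arithmetic Frobenius element at $x$, and put $\psi=\Fr^{\deg x}\gamma^{-1}$. This endomorphism of $K^s$ fixes $\bar k$, so it commutes with $\EE$. The map $\tau^{\deg x}$ identifies $\psi^*\cA$ with $\cA$. Hence $\psi\kappa_v=\alpha_x\kappa_v$, where $\alpha_x\in\cO_v$ is the ratio of the diagonal entries of this identification. Reducing at $x$ gives $j_x=\alpha_x+2+\alpha_x^{-1}$.

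It follows that $\alpha_x\Xi=\Xi\alpha'_x$. Hence $R(\alpha)\Xi=\Xi R(\alpha')$ for every polynomial $R$ over $\Fp$ in several of these elements. So $R(\alpha)=0$ if and only if $R(\alpha')=0$. Comparing $\Fr$-adic orders for high powers of $R$ shows that $v(R(\alpha))$ and $v'(R(\alpha'))$ are proportional.
\end{proof}

\subsection*{The field $F$}
Choose an open set on which Lemma 7 applies to $v'=\mathfrak p$ and each of the finitely many active places $v$. Let $F_1$ be generated by the corresponding $j_x$, and let $F_2$ be its purely inseparable closure in $F$. Then $F/F_2$ is separable. Over its Galois closure, Lemma 6 identifies $\cA$ uniquely with all its conjugates. So $\cA$ descends to an $F_2$-structure. By Lemma 7 this has only one active place, the one below $\mathfrak p$. Since $m_{\mathfrak p}=1$, the local degree of $F/F_2$ at $\mathfrak p$ is $1$.

Replace $F$ by $F_2$. Now \emph{$\mathfrak p$ is the only active place, $m_{\mathfrak p}=1$, and the residue field of $\mathfrak p$ has $q$ elements}. The structure cannot descend along any further separable extension, since $\mathfrak p$ would be the only place in its fibre and would have local degree $1$. So $F$ is purely inseparable over the field generated by the $j_x$, for every level and every dense open subset.

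Let $g\in G$ be arbitrary, and apply Lemma 7 to $\cA$ and $g\cA$ on a common level. The isomorphism it gives preserves orders at $\mathfrak p$, since $j_x$ and $j'_x$ have poles of the same order. So $F$ has the same inseparable degree over the two fields, and the isomorphism extends to an automorphism $\sigma$ of $F$ fixing $\mathfrak p$. By Lemma 6,
\begin{equation}\label{equiv}
g\cA\cong\sigma\cA .
\end{equation}

\subsection*{The place $\infty$}
Let $d_v\in\mathbf Z$ be the sum of the slopes of $\cV$ at $v$. The divisor of $\det\tau$ has degree $0$, so $\sum d_v=0$. By Lang's theorem, Frobenius modules of rank $1$ over $\bar K\otimes F$ are classified by their slopes, which are arbitrary integers, almost all zero, with sum $0$. So twisting $\cV$ can change the $d_v$ in any way that preserves their parities and their sum. Let $\Sigma$ be the set of $v\ne\mathfrak p$ with $d_v$ odd. As $d_{\mathfrak p}$ is odd, $\#\Sigma$ is odd. We use a cusp to show that $\#\Sigma=1$, in the spirit of the properness theorem of \cite{LRS}.

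Work on one component of $F\otimes\bar k$, a field $F_{\bar k}$, with the power of $\tau$ that preserves it. Let $u$ be a parameter at a cusp. By Drinfeld's lemma \cite[Prop.~3.2]{Dr}, after a finite extension of the base there is a $\tau$-stable $F_{\bar k}[[u]]$-lattice on which $\tau$ is not nilpotent modulo $u$. It is not bijective modulo $u$, since then almost all $\rho_v$ would have finite inertia. So the intersection of the images of the lattice under the semilinear maps $\tau^n$ is a line over $F_{\bar k}$. We obtain a vector $e\ne0$ with $\tau e=\lambda e$ and $\lambda\in F_{\bar k}^*$. Let $n_v$ be the slopes of this line. They are integers with sum $0$.

We claim that $n_v$ is at least the smaller slope of $\cV$ at $v$. Otherwise a constant multiple $\tau'$ of the local Frobenius at $v$ fixes $e$ and has positive slopes. Choose a basis of $\cV$ over the principal ideal domain $\bar k[[u,t_v]][1/ut_v]$. Replace $\tau'$ by a power, and multiply the basis by a power of $u$, so that the matrix of $\tau'$ has entries in $t_v\bar k[[u,t_v]]$. Write $e=\sum e_iu^i$ with $e_i\in\bar k((t_v))^2$. For each $r\ge0$, the equation $e=\tau'e$ shows that the least $t_v$-order of the $e_i$ with $i\le r$ exceeds itself, unless they all vanish. So $e=0$, a contradiction.

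Summing over all places, we get
\[
0=\sum_vn_v\ \ge\ \frac{d_{\mathfrak p}-1}2+\sum_{v\ne\mathfrak p}\Bigl\lceil\frac{d_v}2\Bigr\rceil=\frac{\#\Sigma-1}2 .
\]
So $\Sigma$ consists of one place $\infty$. Let $A\subset F$ be the ring of elements regular outside $\infty$.

\subsection*{Proof of the Theorem}
Twist $\cV$ so that its slopes are $(0,1)$ at $\mathfrak p$, $(-\frac12,-\frac12)$ at $\infty$, and zero elsewhere. Then $\cV$ contains a $\tau$-stable $A\otimes\bar K$-lattice on which $\tau$ has a one-dimensional cokernel, supported above $\mathfrak p$. Because the slopes at $\infty$ are negative, this lattice is finitely generated over $\bar K\{\tau\}$ \cite[\S5]{Tae}. It is therefore free of rank $1$. The action of $A$ on it is a Drinfeld module $\phi$ of rank $2$ and characteristic $\mathfrak p$.

For $g\in G$, the automorphism $\sigma$ in (\ref{equiv}) preserves $\Sigma$, so it is an automorphism of $A$. The modules $g\cV$ and $\sigma\cV$ differ by a twist of rank $1$ with all slopes zero, so they are isomorphic. Hence $g\phi$ is isogenous to the twist of $\phi$ by $\sigma$. This remains true when $\phi$ is replaced by a Frobenius twist, so we may assume that $\phi$ is defined over a finite separable cover $X$ of $C_1$ over $\bar k$. The pairs in (i) are accounted for by the pairs $(x,gx)$ with $g\in G$. This proves (i).

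For almost all $v$, the projectivized Tate module of $\phi$ is $\rho_v$ on an open subgroup. By Tate uniformization, a Drinfeld module of rank $2$ fails to have potentially good reduction exactly when its projective inertia group is infinite. So (ii) follows from Lemma 6. At a point $x$ of good reduction, $\phi$ is supersingular exactly when the Frobenius eigenvalues have equal valuations at $\mathfrak p$, that is, when $j_x$ has no pole at $\mathfrak p$. This happens exactly on $S$, and (iii) follows from Section 2. \qed

\end{document}
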